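\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{R})}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HOS}{\mathrm{Homeo}^+(S^1)}
\newcommand{\HOZ}{\mathrm{Homeo}_\Z^+(\R)}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\PL}{\mathcal{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\CC}{\mathcal{C}}

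\title[Components of the space of actions]{Components of the space of surface group actions on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two non-geometric representations of $\pi_1\Sigma_g$ in $\HOS$ are joined by a path whenever they have the same Euler number. Together with Mann's rigidity theorem, this determines all components of the representation space and answers a question of Mann and Wolff. In particular, path-rigid representations are geometric.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spaces of actions and rigidity}

Let $\Gamma$ be the fundamental group of a closed oriented surface $\Sigma_g$ of genus $g\geq 2$, and let $G=\HOS$, with the uniform topology. We study the space $\Hom(\Gamma,G)$ of actions of $\Gamma$ on the circle. Its quotient by semi-conjugacy is the \emph{character space} $X(\Gamma,G)$ of Mann and Wolff \cite{MW}. Following them, we call a representation \emph{rigid} if its class is isolated in $X(\Gamma,G)$, and \emph{path-rigid} if its path component lies in one semi-conjugacy class. Rigid representations are path-rigid.

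The basic deformation invariant is the Euler number, an integer of absolute value at most $2g-2$ \cite{Milnor,Wood}. For actions by M\"obius transformations it is the only one.

\begin{theorem}[Goldman \cite{Goldman}]\label{thm:Goldman}
For each integer $e$ with $|e|\leq 2g-2$, the representations $\Gamma\to\PSL$ of Euler number $e$ form a nonempty path-connected set.
\end{theorem}

\subsection{Geometric representations}

A \emph{Fuchsian} representation is a discrete, faithful representation in $\PSL$. It lifts to the connected $k$-fold cover of the circle exactly when $k$ divides $2g-2$. There are then $k^{2g}$ lifts. They have Euler number $\pm(2g-2)/k$, and are distinguished by the rotation numbers of the generators. A representation is \emph{geometric} if it is semi-conjugate to such a lift, for some $k\geq1$. Fuchsian representations with the same Euler number are conjugate in $G$, so there are $k^{2g}$ geometric semi-conjugacy classes for each $k$ and each sign.

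Matsumoto \cite{Matsumoto87} proved that every representation of Euler number $\pm(2g-2)$ is geometric. Bowden \cite{Bowden} showed that the other geometric representations give additional components of the space of smooth actions. For homeomorphisms, Mann proved the following; a second proof is in \cite{Matsumoto16}.

\begin{theorem}[Mann \cite{Mann}]\label{thm:Mann}
The connected component of a geometric representation in $\Hom(\Gamma,G)$ is its semi-conjugacy class.
\end{theorem}

Thus, for each divisor $k\geq 2$ of $2g-2$, at least $k^{2g}+1$ components have Euler number $(2g-2)/k$. The strongest result we know in the opposite direction is the following.

\begin{theorem}[Mann--Wolff \cite{MW}]\label{thm:MW}
Rigid representations are geometric. So are path-rigid representations of nonzero Euler number.
\end{theorem}

Mann and Wolff left path-rigidity in Euler number zero open. They also asked for the connected components and path components of $X(\Gamma,G)$ \cite[Question~1.7]{MW}, noting that it was unknown whether there are finitely many.

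\subsection{Results}

We show that, apart from the geometric representations, Goldman's theorem holds for homeomorphisms.

\begin{theorem}\label{thm:Main}
For each integer $e$ with $|e|\leq 2g-3$, the non-geometric representations of Euler number $e$ form a nonempty path-connected subset of $\Hom(\Gamma,G)$. Every non-geometric representation belongs to one of these sets, and can be deformed to a representation in $\PSL$.
\end{theorem}

For example, every action of Euler number zero can be deformed to the trivial action. The theorem also shows that Mann's lower bound is sharp.

\begin{corollary}\label{cor:Count}
Each of the spaces $\Hom(\Gamma,G)$ and $X(\Gamma,G)$ has exactly
\[ 4g-5+2\sum_{k\,\mid\,2g-2}k^{2g} \]
connected components, and these are path-connected.
\end{corollary}

In genus $2$ there are $37$ components. We also remove the hypothesis on the Euler number from Theorem~\ref{thm:MW}.

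\begin{corollary}\label{cor:Rigid}
Every path-rigid representation is geometric. More generally, $\rho$ is geometric as soon as every nonseparating simple closed curve has constant rotation number on the path component of $\rho$.
\end{corollary}

\subsection{Strategy of the proof and organization of the article}

Call a nonseparating simple closed curve \emph{regular} for $\rho$ if its periodic set is finite and nonempty, and the fundamental group of its complement has no finite orbit. We minimize the number of periodic points of a regular curve over a whole path component.

\smallskip\noindent\textit{Step 1: finding regular curves.}
We give a procedure that turns a small perturbation of the generators back into a representation. Applied to suitable piecewise linear perturbations, it yields the following.

\begin{proposition}\label{prop:Regular}
Every path component $\CC$ of $\Hom(\Gamma,G)$ contains a representation with a regular curve.
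\end{proposition}

Let $n(\CC)\geq1$ be the least number of periodic points of a regular curve, over all representations in $\CC$.

\smallskip\noindent\textit{Step 2: tight curves.}
A curve realizing this minimum is called \emph{tight}. Bending along it cannot produce a regular curve with fewer periodic points. When $n(\CC)\geq 2$, this determines the cyclic order of the periodic points of many curves.

\begin{theorem}\label{thm:Tight}
If $n(\CC)\geq2$, then $\CC$ contains a geometric representation.
\end{theorem}

\noindent\textit{Step 3: parabolic curves.}
When a curve has just one periodic point, the surface relation can be solved explicitly. We show that all solutions with a given Euler number lie in one path component.

\smallskip
We do not use Theorem~\ref{thm:MW}, but we borrow several ideas from its proof. The main one is to follow periodic points under bending along a chain of curves; the others are indicated where they occur. Step~1 combines Anderson's infinite product trick \cite{Anderson} with a discrete version of the transport of curvature along leaves used by Eliashberg and Thurston \cite{ET}; compare also Li \cite{Li}. The choice of $n(\CC)$ was suggested by Giroux's use of maximal twisting to classify contact structures on circle bundles \cite{Giroux}.

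Section~\ref{sec:Prelim} contains preliminaries. Sections~\ref{sec:Correct}, \ref{sec:Tight} and~\ref{sec:Parabolic} carry out the three steps. Section~\ref{sec:End} concludes the proof and lists some questions.

\section{Preliminaries}\label{sec:Prelim}

\subsection{Curves on surfaces}

We write $[a,b]=aba^{-1}b^{-1}$ and
\[ \Gamma=\langle a_1,b_1,\ldots,a_g,b_g\mid W\rangle,\qquad W=[a_1,b_1]\cdots[a_g,b_g]. \]
A \emph{handle} is a pair $(a,b)$ of elements represented by simple loops that meet only at the base point, and cross there. We then say that $b$ is \emph{dual} to $a$. The handles are the images of $(a_g,b_g)$ under automorphisms of $\Gamma$. If $(a,b)$ is a handle, so are $(b,a)$, $(a,b^{-1})$, $(a,a^jb)$ and $(a,ba^j)$. The element $a$ and its duals generate $\Gamma$, as one sees by identifying opposite sides of a $4g$-gon.

Given a handle $(a,b)$, we choose standard generators with $(a_g,b_g)=(a,b)$, and set
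\[ H=\langle a_1,b_1,\ldots,a_{g-1},b_{g-1}\rangle,\qquad F=\langle H,a\rangle,\qquad c=\prod_{i<g}[a_i,b_i]. \]
The relation becomes $ca=bab^{-1}$, and we denote this element of $F$ by $a'$. The groups $H$ and $F$ are the fundamental groups of the complements of the handle and of the curve $a$, respectively.

\subsection{Actions on the circle}

We refer to \cite{Ghys} for rotation numbers, minimal sets and semi-conjugacy. Lifts to $\HOZ$ are marked with a tilde and ordered pointwise, and $T$ is the positive generator of the deck group. The Euler number $e$ is defined by $\prod_i[\tilde a_i,\tilde b_i]=T^e$. Here and below we write $a$ for $\rho(a)$ when $\rho$ is understood. A \emph{deformation} is always a continuous path of representations.

The periodic set of $f\in G$ is denoted $\Per(f)$. When it is nonempty, its complementary intervals are the \emph{gaps} of $f$. A homeomorphism is \emph{supported in} $Q$ if it is the identity outside $Q$.

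\begin{definition}
Let $(a,b)$ be a handle with $\Per(a)$ finite and nonempty. Then $a$ is \emph{regular} if $F$ has no finite orbit, and $(a,b)$ is \emph{clean} if $b\Per(a)\cap\Per(a)=\emptyset$.
\end{definition}

Regularity depends only on the unoriented free homotopy class of $a$. A finite orbit of $F$ lies in $\Per(a)\cap\Per(a')$, so if $(a,b)$ is clean then $a$ is regular.

The next lemma is standard; compare \cite[\S2]{MW2}.

\begin{lemma}\label{lem:Model}
Every action can be deformed to a semi-conjugate action which is either minimal or an action by rotations.
\end{lemma}

\begin{proof}
If there is a finite orbit, conjugate it to $\frac1N\Z/\Z$; this is a deformation because $G$ is path-connected. Compress the action on the intervals $[\frac iN,\frac{i+1}N]$ affinely into the intervals $[\frac iN,\frac{i+t}N]$, and let each $\gamma$ act on the rest of the circle as the rotation by $\rot(\gamma)$. As $t\to0$ this converges to an action by rotations.

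If there is an exceptional minimal set, then $h\rho=\rho_0h$ for a minimal action $\rho_0$ and a continuous monotone map $h$ of degree one. For $t<1$, the map $\tilde h_t=(1-t)\id+t\tilde h$ is a homeomorphism, and $h_t\rho h_t^{-1}\to\rho_0$ as $t\to1$.
\end{proof}

We call $\rho_0$ the \emph{minimal model} of $\rho$. The map $h$ sends $\Per(\rho(\gamma))$ onto $\Per(\rho_0(\gamma))$. A subgroup has a finite orbit under $\rho$ if and only if it has one under $\rho_0$.

\subsection{Bending deformations}

Let $(a,b)$ be a handle and let $(f_t)$ be a flow commuting with $a$. Replacing $b$ by $bf_t$, without changing the action of $F$, is a deformation called \emph{bending along $a$}. After conjugating by $f_t$, we may equally think of it as replacing $(a,b)$ by $(a,f_tb)$. Up to conjugacy, bending does not affect subsurfaces disjoint from $a$, and it affects every suitably oriented curve crossing $a$ once in the same way as $b$.

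If $X=\Per(a)$ is finite and nonempty, then $(S^1\smallsetminus X)/\langle a\rangle$ is a finite union of circles, and any flow on these circles lifts to a flow commuting with $a$. In particular, every $a$-invariant choice of directions on the gaps is realized by such a flow with fixed set exactly $X$.

The following lemma describes the effect of a long bending. Its measure estimate is a variant of \cite[Lemma~4.8]{MW}, and we include a short proof.

\begin{lemma}\label{lem:Long}
Let $(f_t)$ be a flow on $S^1$ whose fixed set $X$ is finite and nonempty, and let $b\in G$ satisfy $bX\cap X=\emptyset$. Define $\Phi\colon X\to X$ by $\Phi(x)=\lim_{t\to+\infty}f_tb(x)$.
\begin{enumerate}
\item For large $t$, the translation number of $\tilde f_t\tilde b$ equals that of the corresponding lift of $\Phi$.
\item For all $t>0$ outside a set of finite measure, $f_tb$ has exactly twice as many periodic points as $\Phi$.
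\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=b^{-1}X$, and choose disjoint closed intervals $N(x)$ around the points $x\in X\cup Y$. For large $t$, the map $f_tb$ sends the complement of $\bigcup_{y\in Y}N(y)$ into $\bigcup_{x\in X}N(x)$. For $x\in X$, it sends $N(x)$ into the interior of $N(\Phi x)$. This proves (1). It also shows that a periodic orbit lies either in $\bigcup_{y\in Y}N(y)$, or in $\bigcup_jN(x_j)$ for some cycle $(x_j)_{j\in\Z/r}$ of $\Phi$.

Fix such a cycle. Identify the gap containing $b(x_{j-1})$ with $\R$, so that $f_t$ is translation by $t$. The point $x_j$ is then at $+\infty$, and one half of $N(x_j)$ is a half-line $L_j$. In these coordinates, $b$ restricts to a bounded increasing function $\beta_j\colon L_j\to\R$. The periodic orbits in $\bigcup_jN(x_j)$ are the solutions of
\[ z_{j+1}=\beta_j(z_j)+t,\qquad j\in\Z/r. \]
For large $t$ there is a least solution $(z_j(t))$, and it is nondecreasing in $t$. By the equations, $z_j(t)-t$ is nondecreasing too. Hence $|z_j(t)-z_j(t')|\geq|t-t'|$.

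Suppose there is a second solution $(z'_j)$, and choose $j$ minimizing $z'_j-z_j(t)$. Then $z_j(t)$ belongs to
\[ B_j=\{z\in L_j : \beta_j(z')-\beta_j(z)\geq z'-z\text{ for some }z'>z\}. \]
By Vitali's covering lemma, the outer measure of $B_j$ is at most five times the oscillation of $\beta_j$. So, for $t$ outside a set of finite measure, each $N(x_j)$ contains exactly one periodic point. This point is attracting, since the return map sends $N(x_j)$ into its interior.

The inverse of $f_tb$ is conjugate by $b$ to $f_{-t}b^{-1}$. Apply the same argument to this map and the intervals $bN(y)$. For $t$ outside a set of finite measure, the periodic points of $f_tb$ in $\bigcup_{y\in Y}N(y)$ are therefore finite in number and repelling. Attracting and repelling points then alternate, which proves (2).
\end{proof}

\section{Correcting the surface relation}\label{sec:Correct}

In this section only, we rescale the circle to $\R/\pi\Z$. Fix a handle $(a,b)$. A \emph{tuple} $\tau\in G^{2g}$ is an arbitrary assignment of homeomorphisms to the generators. Its \emph{defect} is $W(\tau)\in G$, so representations are the tuples with trivial defect. Two nearby tuples are joined by the \emph{linear path} that interpolates between nearby lifts.

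\subsection{Arithmetic tuples}

We need a dense class of tuples with generic behavior which is preserved by our corrections. We define it by a congruence condition.

Let $\mathcal A\subset\R$ be the ring of numbers $f(\pi)$, where $f$ is a rational function over $\Q$ with no pole at $0$. As $\pi$ is transcendental, $f(\pi)\mapsto f(0)$ is a well-defined homomorphism $\mathcal A\to\Q$, written $\alpha\mapsto\bar\alpha$. Its kernel $\mm$ contains $\pi\Q$, so it is dense in $\R$. Elements outside $\mm$ are invertible in $\mathcal A$.

The \emph{reduction} of an affine map $\alpha x+\beta$, with $\alpha,\beta\in\mathcal A$ and $\bar\alpha\ne0$, is $\bar\alpha x+\bar\beta$. Let $\PL\subset G$ be the group of piecewise linear homeomorphisms whose affine pieces are all of this form and all have the same reduction. Since $\pi\in\mm$, this does not depend on the choice of lift. Reduction is a homomorphism $\PL\to\mathrm{Aff}(\Q)$, and we denote its kernel by $\PL_0$. The maximum and the minimum of two lifts with the same reduction again have that reduction.

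\begin{lemma}\label{lem:PL}\leavevmode
\begin{enumerate}
\item The elements of $\PL$ with any given reduction are dense in $G$.
\item If $Q\subset V\subset S^1$, with $Q$ compact and $V$ open, then some $\omega\in\PL_0$ is supported in a compact subset of $V$ and satisfies $\tilde\omega\geq\id$, strictly on $Q$.
\item If $f\in\PL$ has reduction $2(x-r)+r$, then $\Per(f)$ is finite and lies in $r+\mm$.
\item Any $f\in G$ with finite nonempty periodic set is conjugate to an element of $\PL$ with reduction $2x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The affine maps with a given reduction are dense among all affine maps. For (1), approximate by a piecewise linear map with distinct consecutive slopes, and perturb each piece. For (2), take the maximum of finitely many small tent-shaped maps whose pieces have trivial reduction.

For (3), a point of period $q$ solves $\alpha x+\beta=x+p\pi$, where $p$ is an integer and $\alpha x+\beta$ is a piece of $\tilde f^q$. Here $\bar\alpha=2^q$, so $\alpha-1$ is invertible in $\mathcal A$. The solution is therefore unique, lies in $\mathcal A$, and reduces to $r$.

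For (4), the conjugacy class of $f$ is determined by its action on $\Per(f)$ and by the direction of the return map on each gap. Place the periodic points in $\mm$. On each gap use two affine pieces with distinct slopes in $2+\mm$, making the map concave or convex according to that direction.
\end{proof}

Call a tuple \emph{arithmetic} if all its entries lie in $\PL$, with reduction $2x$ for $a$ and $b_1$, reduction $x+1$ for $b$ and $a_1$, and trivial reduction for the other generators. These reductions satisfy the relation $W$, so the defect of an arithmetic tuple lies in $\PL_0$.

\begin{lemma}\label{lem:Generic}
Suppose that a representation agrees on $F$ with an arithmetic tuple, and that $\Per(a)\neq\emptyset$. Then $(a,b)$ is clean and $H$ has no finite orbit.
\end{lemma}

\begin{proof}
The reduction of $a'=ca$ is $2(x-1)+1$. So $\Per(a)$ is a finite subset of $\mm$, whereas $b\Per(a)=\Per(a')\subset1+\mm$. A finite orbit of $H$ would lie in $\Per(b_1)\subset\mm$, but $a_1(\mm)\subset1+\mm$.
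\end{proof}

\subsection{Moving and absorbing the defect}

For each generator $s$, write $W=w_1sw_2s^{-1}w_3$, and set $u_s=w_1s$ and $v_s=w_1sw_2$. Replacing the entry $s$ of a tuple by $sh$ changes its defect $W$ into
\begin{equation}\label{eq:Move}
(u_shu_s^{-1})(v_sh^{-1}v_s^{-1})\,W,
\end{equation}
where the words are evaluated on the original tuple. This lets us move the defect between the points $u_sz$ and $v_sz$, at the cost of changing $s$ near $z$.

Fix a representation $\rho$. For each generator $s$, fix a closed set $E_s\subset S^1$ on which we do not want to change $s$; it is empty unless we specify otherwise. Let $\sim$ be the equivalence relation generated by
\[ \rho(u_s)z\sim\rho(v_s)z\qquad (z\notin E_s). \]

\begin{lemma}\label{lem:Move}
Let $Q$ be compact and $D$ open, and suppose that every point of $Q$ is equivalent to a point of $D$. Then there are a compact set $Q'\subset D$, neighborhoods $N_s$ of the sets $E_s$, and a continuous map $\tau\mapsto\tau'$, defined on the tuples near $\rho$ with defect supported in $Q$, such that:
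\begin{enumerate}
\item $\rho'=\rho$, and the defect of $\tau'$ is supported in $Q'$;
\item $\tau'(s)=\tau(s)$ on $N_s$;
\item if $\tau$ is arithmetic, so is $\tau'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a sequence in which each of the ordered pairs $(u_s,v_s)$ and $(v_s,u_s)$ occurs infinitely often. Put $D_0=D$. If the $j$th term is a pair $(u,v)$ belonging to $s$, put
\[ V_j=\{\rho(u)z : z\notin E_s,\ \rho(v)z\in D_j\},\qquad D_{j+1}=D_j\cup V_j. \]
The open sets $D_j$ increase and cover $Q$, so one of them contains $Q$. By composing finitely many maps, it suffices to treat the case $Q\subset D_{j+1}$, $D=D_j$.

Let $Q_0\subset V_j$ be a compact neighborhood of $Q\smallsetminus D_j$. Take $\omega$ as in Lemma~\ref{lem:PL}(2), supported in a compact set $Q_1\subset V_j$ and moving every point of $Q_0$. Using the lift of $W=W(\tau)$ close to the identity, define
\[ \tilde\kappa=\min\bigl(\max(\tilde W,\tilde\omega^{-1}),\tilde\omega\bigr). \]
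Then $\kappa$ depends continuously on $\tau$, is supported in $Q_1$, and fixes every point fixed by $W$. For $\tau$ near $\rho$ it equals $W$ on $Q_0$. Hence $\kappa^{-1}W$ is supported in the compact set $Q\smallsetminus\operatorname{int}Q_0\subset D_j$.

Replace $s$ by $sh$, where $h=v_s^{-1}\kappa v_s$ if $(u,v)=(v_s,u_s)$, and $h=u_s^{-1}\kappa^{-1}u_s$ otherwise. By \eqref{eq:Move}, the new defect is, respectively,
\[ (u_shu_s^{-1})\cdot\kappa^{-1}W\qquad\text{or}\qquad(\kappa^{-1}v_sh^{-1}v_s^{-1}\kappa)\cdot\kappa^{-1}W. \]
For $\tau$ near $\rho$, the first factor is supported in a small neighborhood of the compact set $\rho(vu^{-1})Q_1\subset D_j$. Likewise $h$ is supported in a small neighborhood of $\rho(u^{-1})Q_1$, which misses $E_s$. This gives (1) and (2). If $\tau$ is arithmetic, then $W$, $\kappa$ and $h$ all lie in the normal subgroup $\PL_0$ of $\PL$, which gives (3).
\end{proof}

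A small defect supported in the gaps of $a'$ can be removed altogether.

\begin{lemma}\label{lem:Absorb}
Suppose that $\Per(a)\ne\emptyset$, and let $Q\subset S^1\smallsetminus\Per(a)$ be compact. Choose an $a$-invariant sign $\epsilon(J)=\pm1$ for each gap $J$, and put
\[ V=\bigcup_J\bigcup_{j\geq0}a^{\epsilon(J)j}(Q\cap J). \]
Consider the tuples $\tau$ near $\rho$ such that $\tau(a)=a$ on $V$ and $\kappa=\tau(b)^{-1}W(\tau)\tau(b)$ is supported in $Q$. Each of these can be turned into a representation $\tau^*$ by changing only the entry $b$, so that $\tau^*$ depends continuously on $\tau$, $\rho^*=\rho$, and $\tau^*(b)=\tau(b)$ on $\Per(a)$.
\end{lemma}

\begin{proof}
Let $q$ be the period of the periodic points of $a$. The map $(\kappa a)^q$ is close to $a^q$, and equal to it outside a fixed compact subset of the gaps. So, for $\kappa$ near the identity, it has no fixed point in a gap. On each gap define
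\[ \eta=\lim_{N\to\epsilon(J)\infty}(\kappa a)^Na^{-N}, \]
and put $\eta=\id$ on $\Per(a)$. Orbits of $a$ and of $\kappa a$ eventually leave $Q$. Hence this sequence and the sequence of its inverses are eventually constant at each point, and $\eta$ is a homeomorphism with $\eta a\eta^{-1}=\kappa a$.

The time at which the sequence stabilizes at $x$ does not depend on $\kappa$. Thus $\eta(x)$ is continuous in $\kappa$, and by monotonicity so is $\eta\in G$.

According to the sign, $\eta$ is the product of the maps $a^j\kappa a^{-j}$ for $j\geq0$, or of the maps $a^{-j}\kappa^{-1}a^j$ for $j\geq1$. It is therefore supported in $V$, and commutes with $a^{-1}\tau(a)$. It follows that $\eta\tau(a)\eta^{-1}=\kappa\tau(a)$. Setting $\tau^*(b)=\tau(b)\eta$, we obtain
\[ \tau^*(bab^{-1})=W(\tau)\,\tau(bab^{-1})=\tau(ca).\qedhere \]
\end{proof}

We always use these lemmas in succession. If the defect is supported in a compact set $Q'\subset S^1\smallsetminus\Per(a')$, then for tuples near $\rho$ the map $\kappa$ is supported in a small compact neighborhood $Q$ of $b^{-1}Q'$, and Lemma~\ref{lem:Absorb} applies. We call the combined operation \emph{correction}.

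It remains to describe $\sim$. For $s=a_i$ and $s=b_i$, the elements $v_su_s^{-1}$ are the conjugates of $b_i$ and $a_i^{-1}$ by $\bigl(\prod_{j<i}[a_j,b_j]\bigr)a_ib_i$. By induction on $i$, those with $i<g$ generate $H$. In $\Gamma$ we also have $(u_b,v_b)=(a'b,b)$ and $(u_a,v_a)=(a',a'b)$. So, when only $E_a$ and $E_b$ may be nonempty, $\sim$ is generated by
\begin{equation}\label{eq:Sim}
z\sim\gamma z\ \ (\gamma\in H),\qquad bz\sim a'bz\ \ (z\notin E_b),\qquad a'z\sim a'bz\ \ (z\notin E_a).
\end{equation}

\subsection{Regular curves}

\begin{proof}[Proof of Proposition~\ref{prop:Regular}]
Suppose that $\CC$ contains an action by rotations. Then it contains the trivial action, and hence every action in which all the $b_i$ are trivial. Choose one in which $a_g$ has a single fixed point and $a_1$ is an irrational rotation; then $a_g$ is regular. We may therefore assume that $\CC$ contains no action by rotations. By Lemma~\ref{lem:Model}, it contains a minimal action.

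\smallskip\noindent\emph{Step 1: there are a minimal action in $\CC$ and a handle $(a,b)$ such that $a$ has a gap.}
Start with any minimal action in $\CC$ and any handle. If $a$ has finite order, conjugate it to a rotation. Bending by rotations makes $\rot(b)$ irrational, and we then pass to the minimal model and exchange $a$ and $b$. So we may assume that $a$ has infinite order. If $\rot(a)$ is rational, we are done.

If $a$ is conjugate to an irrational rotation, assume it is one. Some dual $b$ is not a rotation. Bending by rotations gives $b$ a fixed point without making it trivial, and the action stays minimal because $a$ is unchanged.

Otherwise $a$ has a minimal Cantor set $K$, and we argue as in \cite[Proposition~4.1]{MW}. By minimality, some dual $b$ sends a point of $K$ into a component $I$ of $S^1\smallsetminus K$. Then $a^N(\overline I)\subset b^{-1}I$ for some $N$. So $ba^N$ is nontrivial and has a fixed point.

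\smallskip\noindent\emph{Step 2: correction.}
Let $J$ be a gap of $a$, and let $O$ be the $a$-orbit of its attracting endpoint. Some homeomorphism with finite periodic set agrees with $a$ on the orbit of $\overline J$. By Lemma~\ref{lem:PL}(4), after conjugating $\rho$ we may assume that $a$ agrees on this orbit with an element $a_0\in\PL$ of reduction $2x$.

Take $E_a=O$. By \eqref{eq:Sim}, equivalence classes are $F$-invariant, and $z\sim bz$ for $z\notin O$. We claim that every class $S$ meets $bJ$.

First suppose that $S$ is finite. The map $b$ sends $S\smallsetminus O$ bijectively to $S\smallsetminus bO$. Each of $O$ and $bO$ is contained in $S$ or disjoint from it, being an orbit of $a$ or $a'$. By counting, $S$ contains both or neither. Thus $S$ is $\Gamma$-invariant, contradicting minimality.

So $S$ has an accumulation point. By minimality, some word in $b^{\pm1}$ and elements of $F$ sends a neighborhood of that point into $bJ$. For all but finitely many starting points, each letter of this word preserves the equivalence class. This proves the claim.

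Lemma~\ref{lem:Move} now moves any small defect into $bJ$, without changing the entry $a$ on some neighborhood $N$ of $O$. Choose an open interval $J'\subset J$ adjacent to the attracting endpoint, so short that $V=\bigcup_{j\geq0}a^jJ'\subset N$. Every point of $bJ$ is carried into $bJ'$ by a power of $a'$. So a second application of Lemma~\ref{lem:Move}, with $E_a=S^1$, moves the defect into $bJ'$. Lemma~\ref{lem:Absorb}, with positive signs, then removes it. This corrects every tuple $\tau$ near $\rho$ with $\tau(a)=a$ on $V$.

There are arithmetic tuples of this kind arbitrarily near $\rho$. Indeed, choose $\tilde f_-<\tilde a<\tilde f_+$ close to $\tilde a$ with reduction $2x$, and use $\min(\max(\tilde a_0,\tilde f_-),\tilde f_+)$ for the entry $a$. Correct the linear path from $\rho$ to such a tuple. The orbit $O\subset\overline V$ stays periodic, so Lemma~\ref{lem:Generic} applies at the end of the corrected path.
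\end{proof}

We need two more applications of correction.

\begin{lemma}\label{lem:Clean}
Let $(a,b)$ be a handle with $a$ regular. There is an arbitrarily small deformation, not changing $a$, after which $(a,b)$ is clean and $H$ has no finite orbit.

Moreover, let $E\subset\Per(a)$ contain at most one point of each $a$-orbit. For each $x\in E$, we may prescribe whether $b(x)$ moves strictly to the right or strictly to the left.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:PL}(4), we may work in a coordinate in which $a\in\PL$ has reduction $2x$. Take $E_a=S^1$ and $E_b=E$. For $z\in E$, the missing relation $bz\sim a'bz$ follows from the others by going round the $a'$-orbit of $bz$. So the equivalence classes are the orbits of $F$. They are infinite, and hence meet $D=S^1\smallsetminus\Per(a')$.

We can therefore correct every tuple near $\rho$ with the same entry $a$, and the correction does not change $b$ on $E$. Choose an arithmetic such tuple with the prescribed displacements, correct the linear path to it, and apply Lemma~\ref{lem:Generic}.
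\end{proof}

\begin{lemma}\label{lem:Semistable}
Suppose that $\tilde a$ has translation number $p/q$ in lowest terms, in units of $T$, and that $\tilde a^q\geq T^p$. Suppose also that $\Per(a)$ is countable and that $F$ has no finite orbit. Then, after a deformation, $a$ is regular, has exactly $q$ periodic points, and still satisfies $\tilde a^q\geq T^p$.

If $\Per(a)$ is finite, the deformation can be arbitrarily small, and we may choose which periodic orbit survives.
\end{lemma}

Passing to $a^{-1}$ gives the same statement when $\tilde a^q\leq T^p$.

\begin{proof}
Take $E_a=S^1$, so that the equivalence classes are the orbits of $F$. A nonempty countable compact invariant set contains a finite orbit. Hence every class meets $D=S^1\smallsetminus\Per(a')$. Lemma~\ref{lem:Move} moves every small defect into $D$, and so provides a compact set $Q$ for Lemma~\ref{lem:Absorb}. We may take $Q$ nonempty.

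We will replace $a$ by $af_t$, for small $t>0$, and then correct. Here $(f_t)$ is a flow with $\tilde f_t\geq\id$ which is trivial on the set $V$ of Lemma~\ref{lem:Absorb} and fixes some periodic orbit of $a$. Since $(\tilde a\tilde f_t)^q\geq\tilde a^q\geq T^p$, the periodic orbits of $af_t$ are exactly the periodic orbits of $a$ fixed pointwise by the flow. In both cases below these form a finite set. No nonempty subset of it is $F$-invariant at time $0$, so $F$ still has no finite orbit for small $t$.

Suppose first that $\Per(a)$ is infinite. Let $V_0\supset V$ be the union of the $a$-orbits of the gaps meeting $Q$. It consists of finitely many gaps. Choose $(f_t)$ with fixed set $\overline{V_0}$. The new periodic set consists of the endpoints of these gaps, so it is finite.

Now suppose that $\Per(a)$ is finite and consists of at least two orbits, and let $O$ be one of them. No gap has both endpoints in $O$. We can therefore choose the signs $\epsilon(J)$ so that $\overline V\cap O=\emptyset$. Choose $(f_t)$ moving the points of $O$ and supported in a small neighborhood of $O$. This removes $O$ and no other orbit. Repeat until one orbit remains.
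\end{proof}

\section{Tight curves}\label{sec:Tight}

This section proves Theorem~\ref{thm:Tight}.

\begin{assumption}
All representations in this section lie in a path component $\CC$ with $n=n(\CC)\geq2$. A curve is \emph{tight} if it is regular and has exactly $n$ periodic points.
\end{assumption}

Given a set of $2k$ points of $S^1$, color its complementary intervals alternately with two colors. The union of the intervals of one color is a \emph{side} of the set. If $U$ is one side, $U^*$ denotes the other. For sides $U,V$ of two such sets, write $U\preceq V$ if $U\subset V$ and each component of $V$ contains exactly one component of $U$. This relation is transitive, and $U\preceq V$ is equivalent to $V^*\preceq U^*$.

\subsection{A tight curve and its duals}

\begin{proposition}\label{prop:Dual}
The integer $n$ is even, say $n=2k$. Let $(a,b)$ be a handle with $a$ tight, and let $X=\Per(a)$. Then $(a,b)$ is clean, $a$ preserves both sides of $X$, and $bU\preceq U$ for one side $U$ of $X$.
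\end{proposition}

\begin{proof}
Until the last step, assume in addition that $(a,b)$ is clean and that $H$ has no finite orbit. The second property persists under bending along $a$. So after any such bending, $b$ is regular as soon as its periodic set is finite and nonempty. By Lemma~\ref{lem:Long} and the minimality of $n$, we obtain:
\begin{equation}\label{eq:Half}
|\Per(\Phi)|\geq n/2\quad\text{for every flow commuting with $a$ with fixed set $X$.}
\end{equation}

List the lifts of the points of $X$ in increasing order as $(x_i)_{i\in\Z}$, and put $J_i=(x_i,x_{i+1})$. Define $\mu\in\Z$ and a nondecreasing map $\phi\colon\Z\to\Z$ by
\[ \tilde a(x_i)=x_{i+\mu},\qquad\tilde b(x_i)\in J_{\phi(i)}. \]
Let $(f_t)$ commute with $a$, have fixed set $X$, and move every gap to the right. For this flow $\Phi$ lifts to $\phi+1$, and for the reverse flow it lifts to $\phi$. Let $r_-\leq r_+$ be the translation numbers of $\tilde f_t\tilde b$ for $t\ll0$ and $t\gg0$. By Lemma~\ref{lem:Long}, they are rational with denominators at most $n$.

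\smallskip\noindent\emph{Step 1: $r_-=r_+$.}
Suppose not. Then $[r_-,r_+]$ contains a reduced fraction $p/q$ with $q<n$. Indeed, if both endpoints have denominator $n$, the interval contains an integer translate of some $[\frac jn,\frac{j+1}n]$ with $0\leq j<n$, and the latter contains $\frac j{n-1}$.

The times at which $\tilde f_t\tilde b$ has translation number $p/q$ form a nonempty, proper, closed subset of $\R$. At a boundary point $t$ of this set, $(\tilde f_t\tilde b)^q-T^p$ does not change sign. Say it is nonnegative; the other case is symmetric.

Let $O$ be a periodic orbit of $f_tb$. Choose a flow commuting with $a$ which fixes the countable set $X\cup\bigcup_{j\in\Z}a^jO$ and moves all other points to the right. Let $h$ be its time-one map. Then $(\tilde h\tilde f_t\tilde b)^q\geq T^p$, with equality on $O$, and equality can hold only at points fixed by $h$. So a bending along $a$ puts the curve $b$ in the situation of Lemma~\ref{lem:Semistable}. That lemma produces a regular curve with $q<n$ periodic points, a contradiction.

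\smallskip\noindent\emph{Step 2: the form of $\phi$.}
Write $r_\pm=p/q$ in lowest terms. The points that are periodic modulo $n$ for $\phi$ and for $\phi+1$ form the sets
\[ A=\{i:\phi^q(i)=i+pn\},\qquad B=\{i:(\phi+1)^q(i)=i+pn\}. \]
These sets are disjoint, because $(\phi+1)^q\geq\phi^q+1$. By \eqref{eq:Half}, each consists of exactly $n/2$ classes modulo $n$, and they partition $\Z$.

Define $\psi=\phi$ on $A$ and $\psi=\phi+1$ on $B$. This is a bijection preserving $A$ and $B$, increasing on each, with $\psi^q(i)=i+pn$. If $i\in A$, $j\in B$ and $i<j$, then $\psi(i)<\psi(j)$. Conversely, if $\psi(i)<\psi(j)$, then iterating gives $\psi^q(i)<\psi^q(j)$, so $i<j$. Thus $\psi$ is increasing, and is the translation by some integer $\nu$. We have shown that $A+\nu=A$, and that
\begin{equation}\label{eq:Phi}
\phi(i)=i+\nu\ \text{ on }A,\qquad\phi(i)=i+\nu-1\ \text{ on }B.
\end{equation}

The handle $(a,ab)$ satisfies the same assumptions, with $\phi+\mu$ in place of $\phi$. Since $A$ is the set where $\phi(i)-i$ is largest, this handle gives the same set $A$, with $\nu+\mu$ in place of $\nu$. Hence $A+\mu=A$.

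\smallskip\noindent\emph{Step 3: $A$ and $B$ alternate.}
As $A+\mu=A$, there is a flow commuting with $a$ that moves $J_i$ to the right for $i\in A$ and to the left for $i\in B$. By \eqref{eq:Phi}, its map $\Phi$ lifts to
\[ i\mapsto\nu+\begin{cases}i+1&\text{if }i\in A,\\ i&\text{if }i\in B,\ i-1\in A,\\ i-1&\text{if }i\in B,\ i-1\in B.\end{cases} \]
Every orbit eventually enters, and then stays in, the set $\{i\in B:i-1\in A\}$. By \eqref{eq:Half}, this set is all of $B$.

So we may take $A=2\Z$, and then $n$, $\mu$ and $\nu$ are even. For even $i$, \eqref{eq:Phi} gives $\tilde b(\overline{J_i})\subset J_{i+\nu}$. This proves the proposition under our additional assumptions. Note that $bX$ lies in a single side of $X$.

\smallskip\noindent\emph{Step 4: the general case.}
Lemma~\ref{lem:Clean} achieves the additional assumptions without changing $a$. So $n$ is even and $a$ preserves both sides of $X$.

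Suppose that $b(x)\in X$ for some $x\in X$, and let $x'$ be the next point of $X$. These two points lie in different $a$-orbits. Lemma~\ref{lem:Clean}, with $E=\{x,x'\}$, then achieves the additional assumptions with $b(x)$ and $b(x')$ in opposite sides of $X$. This contradicts Step~3, so $(a,b)$ is clean. Consequently a small deformation does not change $\phi$, and the conclusion holds for the original representation.
\end{proof}

Call two disjoint simple closed curves \emph{independent} if their union does not separate $\Sigma_g$.

\begin{corollary}\label{cor:Dual}
Let $a$ be tight, and let $X=\Per(a)$.
\begin{enumerate}
\item If $b$ is dual to $a$, then $\Per(b)$ misses $X$ and meets every gap of $a$. If $b$ is also tight, the two periodic sets alternate.
\item Let $b$ be dual to $a$, and let $(f_t)$ be a flow commuting with $a$ with fixed set $X$. Then $f_tb$ has exactly $n$ periodic points for all $t>0$ outside a set of finite measure.
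\item If $\delta$ is independent of $a$, then $a$ remains tight under any bending along $\delta$, and $\pi_1(\Sigma_g\smallsetminus\delta)$ has no finite orbit.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $b(\overline U)\subset U$, so no point of $X$ is periodic for $b$. A power of $b$ maps the closure of each component of $U$ into that component. The same holds for $b^{-1}$ and $U^*$. This proves (1).

For (2), the map $\Phi$ sends the two endpoints of each component of $U$ to one endpoint of a component, and it induces a permutation of the components. So it has $k$ periodic points, and Lemma~\ref{lem:Long} applies.

For (3), choose a dual $b$ disjoint from $\delta$. The handle $(a,b)$ is clean, and bending along $\delta$ changes it only by conjugation. So $a$ stays tight. By (1), the subgroup $\langle a,b\rangle$ of $\pi_1(\Sigma_g\smallsetminus\delta)$ has no finite orbit.
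\end{proof}

\subsection{A closed chain of tight curves}

Let $m=2g+2$, and tile $\HH$ by reflecting a regular right-angled $m$-gon. Map the reflection group to $(\Z/2)^2$ by sending the reflections in odd sides to one generator and those in even sides to the other. The kernel acts freely, and the quotient is a closed orientable surface of genus $g$ made of four tiles. We identify it with $\Sigma_g$.

The $i$th sides of the tiles form a simple closed geodesic $\gamma_i$, for $i\in\Z/m$. It consists of two edges, crosses $\gamma_{i-1}$ and $\gamma_{i+1}$ once each, and is disjoint from the other $\gamma_j$. Any two disjoint curves of this chain are independent: there are at least three curves of each parity, so the four tiles remain connected across the other edges.

\begin{proposition}\label{prop:Chain}
For a suitable choice of this identification, $\CC$ contains a minimal representation for which all the $\gamma_i$ are tight.
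\end{proposition}

\begin{proof}
Take a representation with a tight curve, and choose the identification so that this curve is $\gamma_2$. Whenever $\gamma_j$ is tight, Corollary~\ref{cor:Dual}(2) lets us bend along it so that $\gamma_{j-1}$ and $\gamma_{j+1}$ both have $n$ periodic points. The curve $\gamma_j$ stays tight.

By Lemma~\ref{lem:Clean}, we may assume that the group of the complement of $\gamma_2\cup\gamma_3$ has no finite orbit. Bend along $\gamma_2$ as above. Then $\gamma_3$ is regular, hence tight. By Corollary~\ref{cor:Dual}(3) applied to $\gamma_3$, so is $\gamma_1$.

Suppose that $\gamma_1,\ldots,\gamma_j$ are tight, with $3\leq j<m$, and bend along $\gamma_j$. We use Corollary~\ref{cor:Dual}(3) three times. The curves $\gamma_1,\ldots,\gamma_{j-2}$ remain tight. The curve $\gamma_{j+1}$ is independent of $\gamma_{j-2}$, so it is regular, hence tight. Finally $\gamma_{j-1}$ is independent of $\gamma_{j+1}$, so it is tight too.

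By induction all the $\gamma_i$ become tight. Passing to the minimal model keeps them regular and does not increase their numbers of periodic points, so they stay tight.
\end{proof}

Fix such a representation for the rest of the section. A \emph{line} is a lift to $\HH$ of some $\gamma_i$, and a \emph{half-plane} is a component of the complement of a line. For a line $\ell$, let $X_\ell$ be the periodic set of a generator of its stabilizer. It has $2k$ points, and $X_{\gamma\ell}=\gamma X_\ell$. By Corollary~\ref{cor:Dual}(1), the sets attached to crossing lines alternate.

The next lemma adapts the analysis of $3$-chains in \cite[\S3.2]{MW}, with tightness in place of path-rigidity.

\begin{lemma}\label{lem:Three}
Let $\beta$ be a simple closed curve crossing each of two disjoint curves $\gamma_i,\gamma_j$ exactly once. Let $b\in\Gamma$ generate the stabilizer of a lift of $\beta$, and let $\ell$, $\ell'$, $b\ell$ be consecutive lifts of $\gamma_i$, $\gamma_j$, $\gamma_i$ crossed by this lift. Then there are sides $U$ of $X_\ell$ and $V$ of $X_{\ell'}$ such that
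\[ bU\preceq V\preceq U. \]
\end{lemma}

\begin{proof}
Let $a$ and $d$ generate the stabilizers of $\ell$ and $\ell'$. Then $(a,b)$ is a handle, and we take $U$ from Proposition~\ref{prop:Dual}. The set $\overline U\smallsetminus bU$ consists of $2k$ disjoint closed intervals, each with one endpoint in $X_\ell$ and one in $bX_\ell$.

Let $(f_t)$ be a flow commuting with $d$, with fixed set $X_{\ell'}$. Bend along $\gamma_j$, keeping the action fixed on the stabilizer of the component of $\HH\smallsetminus\Gamma\ell'$ that contains $\ell$. This leaves $a$ unchanged and replaces $b$ by $f_tb$. By Corollary~\ref{cor:Dual}(3), $a$ stays tight. So Proposition~\ref{prop:Dual} gives $f_tbX_\ell\cap X_\ell=\emptyset$ for all $t$.

The flow is transitive on each gap of $d$, so no gap of $d$ meets both $X_\ell$ and $bX_\ell$. Each of our $2k$ intervals therefore contains a point of $X_{\ell'}$, and hence exactly one. The lemma follows.
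\end{proof}

\subsection{Proof of Theorem~\ref{thm:Tight}}

For a half-plane $P$, let $\partial P$ be its boundary line and $P^*$ the opposite half-plane.

\begin{lemma}\label{lem:Nested}
One can assign equivariantly to each half-plane $P$ a side $I(P)$ of $X_{\partial P}$, so that $I(P^*)=I(P)^*$, and $I(P)\preceq I(P')$ whenever $P\subset P'$.
\end{lemma}

\begin{proof}
Say that a line $\ell'$ \emph{lies in} a side $V$ of $X_\ell$ if $V'\preceq V$ for some side $V'$ of $X_{\ell'}$. Two crossing lines cannot lie in opposite sides of $X_\ell$, since every side of one meets every side of the other.

Let $\Delta$ be a tile, bounded by the lines $\ell_1,\ldots,\ell_m$ in cyclic order, and let $3\leq j\leq m-1$. By independence, an arc in $\Delta$ from $\ell_1$ to $\ell_j$ extends in $\Sigma_g$ to a curve $\beta$ as in Lemma~\ref{lem:Three}. So $\ell_j$ lies in a side of $X_{\ell_1}$. Since consecutive lines cross, $\ell_3,\ldots,\ell_{m-1}$ all lie in the same side of $X_{\ell_1}$, and none lies in the other.

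The tile across $\ell_2$ is also bounded by $\ell_1$ and $\ell_3$, so it selects the same side; likewise for the tile across $\ell_m$. Hence this side depends only on the half-plane $P\supset\operatorname{int}\Delta$ bounded by $\ell_1$. We call it $I(P)$. This assignment is equivariant.

Now let $\ell,\ell',b\ell$ be three consecutive lines crossing a fourth line, and take for $\beta$ the image of the fourth line. Lemma~\ref{lem:Three} shows that $b\ell$ lies in $V$ and that $\ell$ lies in $V^*$. Thus $I(P^*)=I(P)^*$.

It remains to prove monotonicity. Suppose first that $\partial P$ and $\partial P'$ support nonadjacent sides of a tile, which then lies between them. Some side $V'$ of $X_{\partial P}$ satisfies $V'\preceq I(P')$. Then $I(P')^*\preceq V'^*$, so $\partial P'$ lies in $V'^*$. Hence $V'^*=I(P^*)$, that is, $V'=I(P)$, as required.

The general case follows by induction on the number of lines separating $\partial P$ from $\partial P'$, using the following standard fact: \emph{two disjoint lines $\ell,\ell'$ not separated by a third line bound a common tile.}

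To check this, take the tiles along $\ell$ on the side of $\ell'$, and choose one, $\Delta$, separated from $\ell'$ by as few lines as possible. Suppose that $\ell'$ does not bound $\Delta$. Then $\ell'$ is covered by the outer half-planes of the sides of $\Delta$. Nonadjacent outer half-planes have disjoint closures, and $\ell'$ cannot cross two adjacent side lines, since three lines cannot be pairwise perpendicular. So $\ell'$ is contained in the outer half-plane of one side line $\ell''\neq\ell$. As $\ell''$ does not separate $\ell$ from $\ell'$, it crosses $\ell$. The tile across $\ell''$ now contradicts the choice of $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Tight}]
For $\xi\in\partial\HH$, consider the half-planes whose ideal boundary contains $\xi$ in its interior. A ray from the interior of a tile to $\xi$ crosses infinitely many lines, so these half-planes shrink to $\xi$ and are directed by inclusion. Put
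\[ K(\xi)=\bigcap_P\overline{I(P)}, \]
the intersection being over this family. By Lemma~\ref{lem:Nested}, $K(\xi)$ has exactly $k$ components, one in each component of each $\overline{I(P)}$. Also $K(\gamma\xi)=\gamma K(\xi)$.

Disjoint half-planes have disjoint sets $I(P)$. It follows that the sets $K(\xi)$ have disjoint interiors, and that no point lies in three of them. A point lying in two of them belongs to the countable set $\bigcup_\ell X_\ell$.

The union of the interiors of the $K(\xi)$ is an invariant open set. It is not the whole circle, by connectedness, so it is empty by minimality. Hence each $K(\xi)$ consists of $k$ points. These vary continuously with $\xi$, because $K(\xi')\subset\overline{I(P)}$ for $\xi'$ near $\xi$, with one point in each component. Therefore
\[ M=\{(\xi,x):x\in K(\xi)\} \]
is a $k$-sheeted covering of $\partial\HH$, and the diagonal action of $\Gamma$ on $M$ lifts the Fuchsian action.

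The second projection $M\to S^1$ is continuous and equivariant, hence onto by minimality. Its fibers have at most two points, and only countably many have two. If it failed to be injective on a small arc, the intermediate value theorem would give an interval of values taken twice. So it is locally injective, hence open. Two points with the same image would then give an open set of values taken twice. So the projection is a homeomorphism.

Our representation is thus conjugate to a lift of a Fuchsian representation, of one orientation or the other, to the connected $k$-fold cover. It is geometric.
\end{proof}

\section{Parabolic curves}\label{sec:Parabolic}

We now fix the standard generators, with $(a,b)=(a_g,b_g)$. Call $f\in G$ \emph{positive parabolic} if it has exactly one fixed point, and its lift with fixed points satisfies $\tilde f\geq\id$. Let $Z_e$ be the set of representations of Euler number $e$ in which $a$ is positive parabolic.

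\begin{proposition}\label{prop:Parabolic}
The set $Z_e$ is empty unless $|e|\leq2g-3$. It is contained in a single path component of $\Hom(\Gamma,G)$.
\end{proposition}

For $\sigma=(a_1,b_1,\ldots,a_{g-1},b_{g-1})\in G^{2g-2}$, put $c_\sigma=T^{-e}\prod_{i<g}[\tilde a_i,\tilde b_i]$. The displacement $c_\sigma(x)-x$ is a well-defined function of $x\in S^1$.

\begin{lemma}\label{lem:Y}
The set $Y_e=\{(\sigma,x):c_\sigma(x)=x\}$ is path-connected if $|e|\leq2g-3$, and is empty otherwise.
\end{lemma}

\begin{proof}
Let $G_0$ be the stabilizer of $0$ in $\HOZ$. For $\alpha,\beta\in\HOZ$, consider the trajectory of a point $y_0$ under their commutator:
\[ y_1=\beta^{-1}y_0,\quad y_2=\alpha^{-1}y_1,\quad y_3=\beta y_2,\quad y_4=\alpha y_3. \]
Put $u=y_2-y_1$ and $v=y_3-y_2$. Define $\alpha_0,\beta_0\in G_0$ by $\beta_0(y)=\beta(y_1+y)-y_0$ and $\alpha_0(y)=\alpha(y_2+y)-y_1$. Then
\[ y_3=y_0+\beta_0(u),\quad y_2=y_3-v,\quad y_1=y_2-u,\quad y_4=y_1+\alpha_0(v). \]
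So, for given $y_0$, the data $(\beta_0,u,\alpha_0,v)$ are arbitrary and determine $(\alpha,\beta)$ continuously. Adding integers to $u$ and $v$ amounts to changing the lifts. We obtain a homeomorphism $G^2\cong(G_0\times S^1)^2$, depending continuously on $y_0\in S^1$, under which
\[ [\alpha,\beta](y_0)-y_0=(\beta_0(u)-u)+(\alpha_0(v)-v). \]

Apply this successively to the $g-1$ commutators, starting from $x$. It identifies $Y_e$ with
\[ S^1\times\Bigl\{(f_j,u_j)_{1\leq j\leq 2g-2} : \sum_j\lambda(f_j,u_j)=e\Bigr\}, \]
where $\lambda\colon G_0\times S^1\to(-1,1)$ is given by $\lambda(f,u)=f(u)-u$.

The map $\lambda$ has a continuous section: over $s$, take $u=\frac{1-s}2$, and let $f$ be affine on $[0,u]$ and on $[u,1]$, with $f(u)=u+s$. Its fibers are path-connected. Indeed, one can first interpolate linearly to make $f$ affine on $[0,u]$ and $[u,1]$, and then slide $u$ to $\frac{1-s}2$. (If $u=0$, then $s=0$ and the first step makes $f$ the identity.)

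The lemma follows, since $\{(s_j)\in(-1,1)^{2g-2}:\sum s_j=e\}$ is convex, and is nonempty exactly when $|e|\leq 2g-3$.
\end{proof}

To extend $\sigma$ to $\Gamma$, we choose $a$ so that $a$ and $ca$ are conjugate. This way of solving commutator equations goes back at least to \cite{EHN}.

\begin{proof}[Proof of Proposition~\ref{prop:Parabolic}]
Let $B_e$ be the set of triples $(\sigma,x,x')\in G^{2g-2}\times S^1\times S^1$ such that either
\[ x=x'\text{ and }c_\sigma(x)=x,\qquad\text{or}\qquad c_\sigma(x)>x\text{ and }c_\sigma(x')<x'. \]
The triples of the first kind form a copy of $Y_e$. Those of the second kind form an open, locally path-connected set.

For $\rho\in Z_e$, let $x$ and $x'$ be the fixed points of $a$ and $a'$. The lift $c_\sigma\tilde a=\tilde b\tilde a\tilde b^{-1}$ is at least the identity, with equality only at $x'$. Hence $c_\sigma(x)=c_\sigma\tilde a(x)\geq x$ and $c_\sigma(x')\leq c_\sigma\tilde a(x')=x'$, and each inequality is strict exactly when $x\neq x'$. This defines a continuous map $Z_e\to B_e$. In particular $c_\sigma$ has a fixed point, so $|e|\leq2g-3$ by Lemma~\ref{lem:Y}.

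\smallskip\noindent\emph{Step 1: this map has a continuous section and path-connected fibers.}
For a nonempty finite set $S\subset S^1$, define
\[ \tilde a_{\sigma,S}(y)=\max(\id,c_\sigma^{-1})\bigl(y+\tfrac12\operatorname{dist}(y,S)\bigr). \]
Both $\tilde a_{\sigma,S}$ and $c_\sigma\tilde a_{\sigma,S}$ are at least the identity. The first fixes exactly the points of $S$ where $c_\sigma\geq\id$. The second fixes exactly the points of $S$ where $c_\sigma\leq\id$. So $S=\{x,x'\}$ gives a continuous choice of $a$ over $B_e$.

For a given triple, the admissible lifts $\tilde a$ are those with $\tilde a\geq\id$ and $\tilde a\geq c_\sigma^{-1}$, with equality exactly at $x$ and at $x'$ respectively. They form a convex set.

Given an admissible $a$, we must choose $b$ conjugating $a$ to $ca$. Map the fundamental domain $[x+\frac12,\tilde a(x+\frac12)]$ affinely to $[x'+\frac12,c_\sigma\tilde a(x'+\frac12)]$, and extend equivariantly. This choice is continuous in all the data. Any other choice differs from it by an element of the centralizer of $a$. That centralizer is isomorphic to $\HOZ$, so it is path-connected. This proves Step~1.

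\smallskip
Consequently each point of $B_e$ determines a path component of $\Hom(\Gamma,G)$, and this component is constant along paths in $B_e$. By Lemma~\ref{lem:Y}, all triples of the first kind determine the same component.

\smallskip\noindent\emph{Step 2: triples of the second kind determine this component too.}
Let $(\sigma,x,x')$ be of the second kind. After a small perturbation, $\sigma$ consists of real-analytic diffeomorphisms. Then $c_\sigma-\id$ changes sign at some isolated zero $z$. Choose $y\neq x$ and $y'\neq x'$ close to $z$, on opposite sides of it, with $c_\sigma(y)>y$ and $c_\sigma(y')<y'$. Sliding both points to $z$ joins $(\sigma,y,y')$ to $(\sigma,z,z)$ in $B_e$.

Now take $a=a_{\sigma,S}$ with $S=\{x,x',y,y'\}$. Its fixed points are $x,y$, and those of $ca$ are $x',y'$. Both maps move all other points to the right. So some $b\in G$ conjugates $a$ to $ca$, with $b(x)=x'$ and $b(y)=y'$. We obtain a representation of Euler number $e$ in which $(a,b)$ is clean.

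By Lemma~\ref{lem:Semistable}, arbitrarily small deformations of this representation remove either fixed point of $a$. They end in $Z_e$, over triples arbitrarily close to $(\sigma,x,x')$ and to $(\sigma,y,y')$ respectively. So these two triples determine the same path component.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main} and last comments}\label{sec:End}

\subsection{Proof of Theorem~\ref{thm:Main} and its corollaries}

Let $\mathrm{Aut}^+(\Gamma)$ be the group of automorphisms induced by orientation-preserving homeomorphisms of the based surface. It acts on $\Hom(\Gamma,G)$ by precomposition, preserving the Euler number. It is transitive on the elements of $\Gamma$ represented by nonseparating simple loops.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $\CC$ be the path component of a non-geometric representation of Euler number $e$. By Theorem~\ref{thm:Mann}, it contains no geometric representation. So $n(\CC)=1$ by Theorem~\ref{thm:Tight}. Thus, for some representation in $\CC$, a nonseparating simple loop or its inverse is positive parabolic. In other words, some image of $\CC$ under $\mathrm{Aut}^+(\Gamma)$ meets $Z_e$.

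By Proposition~\ref{prop:Parabolic}, we get $|e|\leq2g-3$, and $\mathrm{Aut}^+(\Gamma)$ acts transitively on the non-geometric path components of Euler number $e$. It remains to find one such component that is invariant.

For $|e|\leq2g-3$, Theorem~\ref{thm:Goldman} shows that the representations in $\PSL$ of Euler number $e$ exist and lie in one path component. This component is invariant under $\mathrm{Aut}^+(\Gamma)$. If one of these representations were geometric, its minimal model would be a $k$-fold lift of a Fuchsian representation, with $k\geq2$. Every nontrivial element of $\Gamma$ would then act with infinite order and at least four periodic points, which is impossible in $\PSL$. So this component is non-geometric, and it is the only such component of Euler number $e$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Count}]
Each geometric semi-conjugacy class is a connected component, by Theorem~\ref{thm:Mann}. It is path-connected by Lemma~\ref{lem:Model}, since semi-conjugate minimal actions are conjugate. There are $2\sum_{k\mid2g-2}k^{2g}$ such classes. The Euler number is continuous, so the remaining components are the $4g-5$ sets of Theorem~\ref{thm:Main}.

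These finitely many components are open, and each is a union of semi-conjugacy classes. Their images therefore partition $X(\Gamma,G)$ into open, path-connected sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Rigid}]
If $\rho$ is not geometric, its path component satisfies $n(\CC)=1$. By Lemma~\ref{lem:Clean}, it contains a representation with a clean handle $(a,b)$ in which $a$ has a single fixed point. Bend along $a$ by a flow with the same fixed point. By Lemma~\ref{lem:Long}(1), the translation numbers of $\tilde f_t\tilde b$ for $t\ll0$ and $t\gg0$ differ by $1$. So $\rot(b)$ takes every value on $\CC$.
\end{proof}

\subsection{Comments and further questions}

\subsubsection{Smooth actions}
The conjugacy built in Lemma~\ref{lem:Absorb} is in general not differentiable at the periodic points. So our paths need not consist of smooth actions, even when their endpoints do.

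\begin{question}
Are two non-geometric actions by $C^\infty$ diffeomorphisms, with the same Euler number, joined by a path of such actions?
\end{question}

\subsubsection{Local rigidity}
By Theorem~\ref{thm:Main} and Corollary~\ref{cor:Rigid}, a non-geometric semi-conjugacy class is never open. We have not shown that it has empty interior, since the bendings of Section~\ref{sec:Tight} are large. The following question from \cite[\S6.2]{MW} is therefore not settled here.

\begin{question}
Can a non-geometric representation have a neighborhood in $\Hom(\Gamma,G)$ contained in its semi-conjugacy class?
\end{question}

\end{document}
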